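# The Grothendieck–Riemann–Roch theorem without projective hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grothendieck–Riemann–Roch theorem for every proper local complete intersection morphism of quasi-compact quasi-separated schemes, in the K-theory of perfect complexes. This solves the problem posed by Grothendieck in SGA 6, Exposé XIV, §2. No projectivity, regularity, noetherian hypothesis or base field is needed. The theorem also holds for higher K-groups and for derived algebraic spaces. The proof is functorial and gives a Deligne–Riemann–Roch isomorphism for all proper flat local complete intersection families. It uses the derived Hilbert scheme of two points to reduce the theorem to the case of a double cover.

## 1. Introduction

### The problem and previous results

Let $f:X\to Y$ be a proper local complete intersection (lci) morphism. The Riemann–Roch theorem of [SGA6, VIII] describes $f_*:K_0(X)\to K_0(Y)$ modulo torsion when $f$ is projective and $Y$ has an ample line bundle. Its proof factors $f$ as a regular immersion followed by a projective bundle. In [SGA6, XIV.2] Grothendieck asked for the theorem without projective hypotheses, and wrote that this would require "l'introduction d'idées essentiellement nouvelles". Later results are of two kinds.

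*Proper morphisms, in homotopy invariant theories.* Fulton and Gillet [FG] proved the theorem for coherent sheaves and Chow groups over a field. Navarro and Navarro [NN] proved it in homotopy K-theory $KH$, for schemes smooth over a finite-dimensional noetherian base. Khan [Kh1] treated quasi-smooth morphisms of derived stacks in rational $\mathbb A^1$-invariant theories. These methods suffice for regular schemes, but they lose part of the K-theory of singular ones. For example, they do not see the additive group inside the Picard group of a complex cuspidal cubic.

*Projective morphisms, without homotopy invariance.* Khan [Kh2, Thm. 6.22] extended the theorem of SGA 6 to projective quasi-smooth morphisms of derived algebraic spaces. Non-$\mathbb A^1$-invariant motivic homotopy theory provides duality for smooth projective morphisms [AHI] and Gysin maps for regular immersions [Ta]. Following Deligne's program [De], Eriksson and Freixas i Montplet [EF] lifted the degree one formula to a canonical isomorphism of $\mathbb Q$-line bundles, for flat, locally projective lci morphisms.

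As far as I know, Grothendieck's problem remained open for singular $Y$, even over $\mathbb C$.

### Results

Throughout, *algebraic space* means quasi-compact quasi-separated derived algebraic space. This includes all ordinary quasi-compact quasi-separated schemes. A morphism $f$ is *quasi-smooth of dimension $d\in\mathbb Z$* if it is locally of finite presentation and its cotangent complex $L_f$ is perfect, of Tor-amplitude $[-1,0]$ and rank $d$. For ordinary schemes this means lci of virtual relative dimension $d$. Put $T_f=L_f^\vee$.

Write $K_n$ for the K-groups of perfect complexes, $n\ge0$. Let $F^iK_n(X)_{\mathbb Q}$ be the sum of the Adams eigenspaces of weight $\geq i$. For $n=0$ this is Grothendieck's $\gamma$-filtration (Lemma 2.2).

**Theorem A.** *Let $f:X\to Y$ be a proper quasi-smooth morphism of algebraic spaces, of dimension $d$. Then*
$$f_*\,F^iK_n(X)_{\mathbb Q}\subset F^{i-d}K_n(Y)_{\mathbb Q}.$$
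*If $f_*^{\rm gr}$ is the induced map of graded groups, then for all $x\in K_n(X)$,*
$$\operatorname{ch}(f_*x)=f_*^{\rm gr}\big(\operatorname{ch}(x)\operatorname{td}(T_f)\big).$$

We deduce this from a sharper statement, in which only $2$ is inverted. Here $\theta^2$ is Bott's multiplicative class, equal to $1+\ell$ on a line bundle $\ell$.

**Theorem B.** *For $f$ and $x$ as above,*
$$\psi^2(f_*x)=f_*\big(\theta^2(L_f)^{-1}\,\psi^2x\big)\quad\text{in }K_n(Y)[1/2].$$

Now let $f:X\to S$ be a proper flat lci morphism of ordinary algebraic spaces, of relative dimension $d$, and put $\lambda_f=\det Rf_*$. For perfect complexes $E_i$ and $k_1+\dots+k_r=d+1$, define the intersection bundle
$$\langle c_{k_1}(E_1)\cdots c_{k_r}(E_r)\rangle_{X/S}=\lambda_f\Big(\prod_i\gamma^{k_i}(E_i-\operatorname{rk}E_i)\Big).\tag{1.1}$$
Extend this $\mathbb Q$-linearly, ignoring monomials of other degrees. For locally projective $f$ these are the $\mathbb Q$-line bundles used in [EF] (Remark 6.3).

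**Theorem C.** *For every such $f$ and every perfect complex $E$ on $X$, there is a canonical isomorphism of $\mathbb Q$-line bundles*
$$\lambda_f(E)\simeq\langle\operatorname{ch}(E)\operatorname{td}(T_f)\rangle_{X/S}.$$
*It is functorial in $E$, additive on exact sequences, and compatible with base change and with isomorphisms of $S$-spaces.*

This is the degree one case of a canonical isomorphism in all degrees (Theorem 6.2). I do not prove that it agrees with the isomorphism of [EF] for projective $f$. Nor do I treat the further properties proved there, such as compatibility with composition and duality, or boundedness of denominators.

### Method

Let $h:H\to Y$ be the derived Hilbert scheme of two points of $X/Y$, with universal double cover $q:B\to H$ and evaluation map $u:B\to X$. The new ingredient is Theorem 4.1, which for $d\geq0$ implies
$$\psi^2f_*-f_*\psi^2=h_*\,(\psi^2q_*-q_*\psi^2)\,u^*.$$
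The right side involves only a double cover and is easy to compute. The projective Riemann–Roch theorem is not used.

The idea of deriving Adams–Riemann–Roch from the diagonal of $X\times_YX$ is Nori's [No]; see also [Kö]. Rössler [Rö] made it functorial for smooth projective morphisms with $2$ invertible on the base. Replacing equivariant K-theory by the Hilbert scheme lets us include characteristic $2$, and its derived structure lets us include singular fibres. For complex surfaces, related formulas for tautological bundles are due to Danila and Scala [Sc].

### Conventions

Fibre products, zero loci and functors on quasi-coherent complexes are derived. Base change, the projection formula and the Künneth formula therefore hold without flatness hypotheses, and direct images commute with colimits. Proper quasi-smooth morphisms preserve perfect complexes ([Lu, Thm. 6.1.3.2]; see also [To]).

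A *standard chart* of dimension $d$ over an affine $Y$ is the zero locus of $c$ polynomials in $\mathbb A^N_Y$, where $N-c=d$. Every affine quasi-smooth $Y$-scheme is Zariski covered by standard charts [KR, §2].

## 2. Operations on K-theory

This section assembles known results in the form we need. Let $K(T)$ be the nonconnective K-theory spectrum of $\operatorname{Perf}(T)$. Let $\Lambda$ be a subring of $\mathbb Q$ or a polynomial ring over one. Put $\mathcal K_\Lambda(T)=\Omega^\infty(K(T)\otimes\Lambda)$, where $K(T)\otimes\Lambda$ is the evident direct sum of localizations of $K(T)$, and put $\mathcal K=\mathcal K_{\mathbb Z}$.

An *operation* is a map of presheaves $\mathcal K^r\to\mathcal K_\Lambda$ on algebraic spaces. Let $\mathrm{Sm}$ be the category of smooth separated $\mathbb Z$-schemes of finite type.

**Lemma 2.1.** *Homotopy classes of operations correspond bijectively to natural maps of sets $K_0^r\to K_0\otimes\Lambda$ on $\mathrm{Sm}$.*

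*Proof.* The presheaf $\mathcal K_\Lambda$ satisfies Nisnevich excision [TT], [Kh2, §2]. So it is a Nisnevich sheaf, right Kan extended from affine schemes [Lu, §3.7]. On affine schemes, $\mathcal K$ is left Kan extended from smooth $\mathbb Z$-algebras, by a theorem of Bhatt and Lurie [EHKSY, App. A]. So is $\mathcal K^r$, because the colimits involved are sifted. Hence the space of operations is unchanged by restriction to $\mathrm{Sm}$.

On $\mathrm{Sm}$, the target is $\mathbb A^1$-invariant and $\mathcal K$ is motivically equivalent to $\mathbb Z\times\mathrm{Gr}$ [MV]. The K-groups of products of Grassmannians are free over $K_*(\mathbb Z)$ on classes of degree zero, and the restriction maps between them are surjective. So the $\lim^1$ terms vanish. Under this condition, the assertion is Riou's theorem [Ri, §§1.1–1.2]. ∎

Thus $\lambda^i,\gamma^i,\psi^k,\theta^2$ and the identities among them extend from $\mathrm{Sm}$ to all algebraic spaces. We call these *universal identities*. In particular, $K_0(T)$ is a $\lambda$-ring, $\psi^k$ is additive on $K_n(T)$, and $\psi^k(ax)=\psi^k(a)\psi^k(x)$ for $a\in K_0(T)$.

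Exterior and symmetric powers extend canonically to functors $\Lambda^i,\operatorname{Sym}^i$ on $\operatorname{QCoh}(T)$. They commute with pullbacks and filtered colimits, preserve perfect complexes, and are polynomial of degree $\le i$, meaning $i$-excisive [BGMN, Thm. 2.19].

By [BGMN, Thm. 1.1], the K-theory space of a small idempotent complete stable $\infty$-category is functorial for polynomial functors, compatibly with the classes of objects. A fibre sequence $F'\to F\to F''$ of polynomial functors is a polynomial functor to the category of fibre sequences. The additivity theorem therefore gives $K(F)\simeq K(F')+K(F'')$.

The operations $K(\Lambda^i)$ and $S^i=K(\operatorname{Sym}^i)$ have the usual values on vector bundles and satisfy the usual addition formulas on $K_0$. Lemma 2.1 gives $K(\Lambda^i)=\lambda^i$ and
$$\psi^2=K(\otimes^2)-2K(\Lambda^2),\qquad\text{where }\otimes^2E=E\otimes E.\tag{2.1}$$
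For $a$ of rank $d$ it also gives
$$S_t(a):=\sum_iS^i(a)t^i=\lambda_{-t}(-a)=(1-t)^{-d}\,\gamma_{t/(t-1)}(d-a).\tag{2.2}$$

**Lemma 2.2.** *Let $T$ be an algebraic space.*

*(a) For a line bundle $\ell$, the class $1-\ell$ is nilpotent. Hence $1+\ell$ is invertible in $K_0(T)[1/2]$.*

*(b) The series $S_t(a)$ lies in the subring $K_0(T)[t,(1-t)^{-1}]$ of $K_0(T)[[t]]$. Its value at $t=-1$ is $\theta^2(a)^{-1}$.*

*(c) We have $K_n(T)_{\mathbb Q}=\bigoplus_{i\ge0}K_n(T)^{(i)}$, where $\psi^k$ acts on $K_n(T)^{(i)}$ by $k^i$. For $n=0$, the filtration $F^i=\bigoplus_{j\geq i}K_0(T)^{(j)}$ is the $\gamma$-filtration, and the projections $\operatorname{ch}_i$ onto the summands are the components of the Chern character.*

*Proof.* On $\mathrm{Sm}$, the series $\gamma_t(a-\operatorname{rk}a)$ is a polynomial. By Lemma 2.1 with $\Lambda=\mathbb Z[t]$, the same holds on $T$. Since $\gamma_t(1-\ell)=\sum(1-\ell)^it^i$, this proves (a). With (2.2) it proves the first claim of (b). The second claim is a universal identity, checked on line bundles by the splitting principle.

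Part (c) is classical on $\mathrm{Sm}$ for $n=0$. Apply Lemma 2.1 to $\sum\operatorname{ch}_iz^i:K_0\to K_0\otimes\mathbb Q[z]$. We obtain linear maps $\operatorname{ch}_i$ on $K_n(T)_{\mathbb Q}$, almost all zero on any given element, with $\psi^k=\sum k^i\operatorname{ch}_i$ for $k\geq1$. The relations $\psi^1=\mathrm{id}$ and $\psi^k\psi^l=\psi^{kl}$ give the decomposition.

The universal identities $\operatorname{ch}_j\gamma^i(a-\operatorname{rk}a)=0$ for $j<i$ show that $F^i_\gamma\subset F^i$. Conversely, $\psi^2$ acts by $2^m$ on $F^m_\gamma/F_\gamma^{m+1}$, which forces $K_0(T)^{(i)}\subset F^i_\gamma$. The Chern classes are then $c_k(a)=\operatorname{ch}_k\gamma^k(a-\operatorname{rk}a)$, and Newton's formulas for $\operatorname{ch}_i$ in terms of the $c_k$ are universal identities. ∎

For every $n$, the Chern character is the identification of $K_n(T)_{\mathbb Q}$ with its associated graded group given by (c). As in the proof above, the Todd class is a finite sum. For $L$ of rank $d$ we have the universal identity
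$$\theta^2(L)\;\psi^2\operatorname{td}(L^\vee)=2^d\operatorname{td}(L^\vee).\tag{2.3}$$
On a line bundle it reads $(1+e^{-z})\frac{2z}{1-e^{-2z}}=\frac{2z}{1-e^{-z}}$.

## 3. The derived Hilbert scheme of two points

### Double covers

Commutative algebras that are locally free of rank $2$ form an ordinary smooth algebraic stack over $\mathbb Z$. A *double cover* $q:Z\to T$ is a pullback of the universal cover of this stack.

Put $\mathcal W=q_*\mathcal O_Z$ and $\ell=\Lambda^2\mathcal W$. We also write $\ell$ for its pullbacks. Let $\sigma$ be the involution $w\mapsto\bar w=\operatorname{tr}(w)-w$, and put $[w]=1\wedge w$. For a separated morphism $X\to Y$, put
$$I_{X/Y}=\operatorname{fib}(\mathcal O_{X\times_YX}\to\Delta_*\mathcal O_X).$$
The following facts are checked on the universal cover, where locally $\mathcal W=\mathcal O[w]/(w^2-bw+c)$.

**(D1)** The sequence $\mathcal O_T\to\mathcal W\xrightarrow{[\ ]}\ell$ is exact, and $a\wedge b=[\bar ab]$.

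**(D2)** The map $[w]\mapsto1\otimes w-w\otimes1$ is an equivalence $(1,\sigma)_*\ell\simeq I_{Z/T}$.

**(D3)** Define $\delta:\ell\to\mathcal O_Z$ by $\delta[w]=\bar w-w$. A section of $q$ splits $\mathcal W$ as $\mathcal O\oplus\ell$, with $vv'=\delta(v)v'$ for $v,v'\in\ell$. This identifies the total space of the universal cover with the stack $[\mathbb A^1/\mathbb G_m]$ of pairs $(\ell,\delta)$.

### The Hilbert functor

Let $f:X\to Y$ be separated and quasi-smooth. For $T$ over $Y$, a $T$-point of $H=H_X$ is a double cover $Z\to T$ with a closed $T$-immersion $Z\to X\times_YT$. The universal cover gives a commutative square
$$\begin{array}{ccc}B&\xrightarrow{\ u\ }&X\\ {\scriptstyle q}\downarrow\ \ &&\ \ \downarrow{\scriptstyle f}\\ H&\xrightarrow{\ h\ }&Y\end{array}\tag{3.1}$$
whose formation commutes with base change on $Y$. A geometric point of $H$ is *ramified* if its $Z$ is not reduced.

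Put $\pi=(u,u\sigma):B\to X\times_YX$. By (D2), pullback along $B\times_HB\to X\times_YX$ gives a map
$$I_{X/Y}\to\pi_*\ell,\qquad1\otimes a-a\otimes1\mapsto[a].\tag{3.2}$$

*Affine space.* For $X=\mathbb A^N_Y$, a point of $H$ is a double cover with sections $x_1,\dots,x_N$ of $\mathcal W$ such that the $[x_i]$ generate $\ell$. Where $[x_k]$ generates, $1,x_k$ is a basis of $\mathcal W$, so this open set is $\mathbb A_Y^{2N}$.

By (D3), a point of $B$ is a pair $(\ell,\delta)$ together with $a\in\mathcal O^N$ and generators $v\in\ell^{\oplus N}$. Its image under $\pi$ is $(a,a+\delta v)$. Thus $\pi$ is the blow-up of the diagonal, and $\delta$ identifies $\ell$ with the ideal of the exceptional divisor.

**Lemma 3.1.** *The functor $H$ is an algebraic space, separated and quasi-smooth over $Y$. If $f$ is proper, so is $h$.*

*Proof.* We may assume $Y$ affine. For a standard chart $U\subset\mathbb A^N_Y$, the functor $H_U$ is the zero locus in $H_{\mathbb A^N}$ of the equations of $U$, viewed as sections of $\mathcal W$. So it is a quasi-smooth scheme.

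Given an étale map $U\to X$, let $H'_U\subset H_U$ be the open locus where $Z$ also embeds in $X$. It contains all ramified points. The fibre of the natural map
$$e:H'_U\to H$$
over $Z\subset X\times_YT$ parametrizes the lifts of $Z$ to $U$. It is the Weil restriction along $Z\to T$ of the affine étale morphism $Z\times_XU\to Z$. Hence $e$ is affine and étale.

Cover $X$ by finitely many such charts. The images of the $H'_U$ contain all ramified points of $H$. The other points form the open subfunctor $(X\times_YX\setminus\Delta)/(\mathbb Z/2)$. So $H$ is a quasi-compact quasi-smooth derived Deligne–Mumford stack.

Its restriction to ordinary schemes is the usual Hilbert functor of subschemes of length two. This functor is set-valued and separated. For proper $f$ it satisfies the valuative criterion, by taking flat closures. ∎

For $L$ perfect of Tor-amplitude $[-1,0]$ on $X$, let $p:\mathbb P(L)\to X$ parametrize line bundles $\ell$ with a map $L\to\ell$ that is surjective on $H^0$. Locally $L=\operatorname{cofib}(\mathcal O^c\to\mathcal O^N)$, and $\mathbb P(L)$ is the zero locus of $c$ linear forms in $\mathbb P^{N-1}$. So $p$ is proper and quasi-smooth.

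**Lemma 3.2.** *(a) The zero locus of $\delta$ in $B$ is $\mathbb P(L_f)$, compatibly with $\ell$ and with the maps to $X$.*

*(b) If $L$ has rank $d\geq0$, then $\operatorname{Sym}^nL\simeq p_*\ell^n$ for all $n\ge1$.*

*Proof.* (a) By (D3), a $T$-point of the zero locus is a line bundle $\ell$ with a closed immersion of the trivial square-zero extension $\operatorname{Spec}(\mathcal O_T\oplus\ell)$ into $X\times_YT$. By definition of $L_f$, this is a point $x\in X(T)$ with a surjection $x^*L_f\to\ell$.

(b) Locally $\operatorname{Sym}L$ is the Koszul complex of $c$ linear forms in $S=\mathcal O[y_1,\dots,y_N]$. The fibre of the natural map $\operatorname{Sym}L\to\bigoplus_{n\in\mathbb Z}p_*\ell^n$ is this complex tensored with the local cohomology $H^N_{(y)}(S)[-N]$. The latter lives in graded degrees $\le-N$. So the fibre lives in graded degrees $\le c-N=-d\le0$. ∎

## 4. The two-point formula

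Let $F$ be a family of endofunctors of the categories $\operatorname{QCoh}(T)$ that commutes with pullback. For a morphism $g$, adjunction gives a map $Fg_*\to g_*F$. Put
$$D^F_g(E)=\operatorname{fib}\big(F(g_*E)\to g_*F(E)\big).$$
This commutes with base change. Any commutative square, such as (3.1), gives a map
$$\kappa^F_E:D_f^F(E)\to h_*D_q^F(u^*E),$$
and these maps are compatible with pasting of squares. The same definitions apply to the bifunctor $(E,E')\mapsto E\otimes E'$ and give maps $\kappa_{E,E'}$.

**Theorem 4.1.** *Let $f$ be proper and quasi-smooth of dimension $d\ge0$, and let $F$ be $\otimes^2$ or $\Lambda^2$. Then $\kappa^F_E$ is an equivalence for every perfect complex $E$ on $X$.*

We first compute on a universal chart, and then globalize.

### The universal chart

Fix $N\geq c\geq0$ and $m\geq1$. Let $R_0$ be the polynomial ring over $\mathbb Z$ on the coefficients of $c$ generic polynomials $s_1,\dots,s_c$ of degree $\le m$ in $x_1,\dots,x_N$. Put
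$$A=R_0[x_1,\dots,x_N],\qquad R_j=R_0[t_1,\dots,t_j],$$
and make $A$ an $R_j$-algebra by $t_i\mapsto s_i$. Every standard chart of dimension $\geq0$ is a base change of some $\operatorname{Spec}A\to\operatorname{Spec}R_c$.

Let $H_j,B_j$ be the spaces of §3 for $\operatorname{Spec}A\to\operatorname{Spec}R_j$. By (D1), $H_j$ is the zero locus in $H_0$ of the sections $[s_1],\dots,[s_j]$ of $\ell$. On the open set where $[x_k]$ generates $\ell$, the equation $[s_i]=0$ eliminates the coefficient of $x_k$ in $s_i$. So these sections form a regular sequence, and $H_j,B_j$ are ordinary schemes.

**Proposition 4.2.** *For $0\le j\le c$, the following natural maps are equivalences:*

*(a) $I_{A/R_j}\to R\Gamma(B_j,\ell)$, and also $\pi^*:A\otimes_{R_j}A\to R\Gamma(B_j,\mathcal O)$ if $j<N$;*

*(b) $\Lambda^2_{R_j}A\to R\Gamma(H_j,\ell)$.*

In each case the source lives in cohomological degrees $\le0$ and the target in degrees $\geq0$. We show that both are concentrated in degree $0$. The maps can then be identified on elements.

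*Proof.* The case $N=0$ is trivial, so let $N\geq1$.

(a) Let $I\subset A\otimes_{R_0}A$ be the ideal of the diagonal, and let $I^n$ be the whole ring for $n\le0$. The cohomology of the blow-up $B_0$ is well known [SGA6, VII.3]:
$$R\Gamma(B_0,\ell^n)=I^n\qquad(n>-N).\tag{4.1}$$
Here $[s_i]$ corresponds to $g_i=1\otimes s_i-s_i\otimes1$.

Resolve $\mathcal O_{B_j}$ on $B_0$ by the Koszul complex, whose terms are sums of copies of $\ell^{-r}$ with $0\le r\le j$. For $j<N$, (4.1) identifies $R\Gamma(B_j,\mathcal O)$ with the Koszul complex of $g_1,\dots,g_j$ on $A\otimes_{R_0}A$. This complex computes $A\otimes_{R_j}A$.

For $j\le N$, (4.1) identifies $R\Gamma(B_j,\ell)$ with the subcomplex whose degree zero term is $I$. This subcomplex computes $I_{A/R_j}$. On $H^0$ these identifications are the natural maps.

(b) *The case $j=0$.* By base change we may replace $R_0$ by $\mathbb Z$. Write $A\otimes A=\mathbb Z[x,y]$ with $y_i=1\otimes x_i-x_i\otimes1$. Then $I=(y)$, $\sigma x=x+y$ and $\sigma y=-y$.

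Splicing the twists of (D1) gives a resolution $\ell\to q_*\ell\to q_*\ell^2\to\cdots$ of $\ell$ on $H_0$. By (4.1) the sheaves $q_*\ell^n$ are acyclic. Their sections form the part in degrees $\geq1$ of the complex
$$C^\bullet=\big[I^0\xrightarrow{\partial_0}I^1\xrightarrow{\partial_1}I^2\to\cdots\big],\qquad\partial_n=(-1)^n\sigma-1.$$
Indeed, if $v$ is a local generator of $\ell$ on $H_0$, the differential sends $w\,\delta(v)^n$ to $(\bar w-w)\,\delta(v)^n$, and $\sigma\delta(v)=-\delta(v)$.

The map in (b) sends $a\wedge b$ to $\delta[\bar ab]=a\otimes b-b\otimes a$. It therefore identifies $\Lambda^2A$ with the image of $\partial_0$. So we must show that $C^\bullet$ is exact in positive degrees. In each polynomial degree it is a bounded complex of finite free $\mathbb Z$-modules, so it suffices to check this modulo every prime.

Modulo an odd prime, a cycle $z\in I^n$ with $n\geq1$ satisfies $\partial_{n-1}z=-2z$. Hence it is a boundary.

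Modulo $2$, filter $C^\bullet$ by the subcomplexes $I^{\bullet+r}$, $r\geq0$. The filtration is finite in each polynomial degree. The $r$-th graded piece is the part of $y$-degree $\geq r$ of
$$\Big(\mathbb F_2[x,y],\ \nabla=\sum_iy_i\frac{\partial}{\partial x_i}\Big),$$
with $y$-degree $r$ placed in degree $0$. For $N=1$ we have $\nabla(x^ay^b)=ax^{a-1}y^{b+1}$, so the cohomology of $\nabla$ is $\mathbb F_2[x^2]$. By the Künneth formula, it lies in $y$-degree $0$ for all $N$. Hence every graded piece is exact in positive degrees, and so is $C^\bullet/2$.

*From $j$ to $j+1\le c$.* Write $R=R_j$, $t=t_{j+1}$ and $s=s_{j+1}$. Since $j<N$, part (a) shows that $a\otimes b\mapsto\bar ab$ is an equivalence $A\otimes_RA\simeq R\Gamma(H_j,\mathcal W)$. Compare (D1) with the fibre sequence
$$\Gamma^2_RA\to A\otimes_RA\to\Lambda^2_RA,$$
where $\Gamma^2$ is the derived divided square. By $a\wedge b=[\bar ab]$ and the inductive hypothesis, $\Gamma_R^2A$ and $R\Gamma(H_j,\mathcal O)$ are concentrated in degree $0$. They are isomorphic by $a^{[2]}\mapsto\bar aa$.

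Now $H_{j+1}\subset H_j$ is the Cartier divisor of $[s]$, and $\bar aa\,[s]=a\wedge sa$. Therefore the map
$$\mu:\Gamma^2_RA\to\Lambda^2_RA,\qquad a^{[2]}\mapsto a\wedge ta,$$
is injective, with cokernel $R\Gamma(H_{j+1},\ell)$.

On the other hand, for every free $R[t]$-module $M$ the sequence
$$0\to\Gamma^2_RM\xrightarrow{\ \mu\ }\Lambda^2_RM\to\Lambda^2_{R[t]}M\to0\tag{4.2}$$
is exact. For $M=R[t]$, the module $\Gamma^2_RM$ consists of the symmetric polynomials in two variables $t',t''$. The module $\Lambda_R^2M$ consists of their multiples by $t''-t'$, and $\mu$ is multiplication by $t''-t'$. For a direct sum $M\oplus M'$, the cross terms form the standard exact sequence
$$0\to M\otimes_RM'\xrightarrow{1\otimes t-t\otimes1}M\otimes_RM'\to M\otimes_{R[t]}M'\to0.$$
This proves (4.2).

Apply (4.2) to a simplicial free resolution of $A$ over $R[t]$. We find that $\Lambda^2_{R[t]}A$ is also the cokernel of the injective map $\mu$. The resulting isomorphism with $R\Gamma(H_{j+1},\ell)$ respects the surjections from $\Lambda^2_RA$, so it is the natural map. ∎

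### Proof of Theorem 4.1

Both sides are perfect and commute with base change, so we may assume that $Y$ is the spectrum of a field. We then prove the assertion for all separated quasi-smooth $X$ of dimension $\geq0$ and all $E\in\operatorname{QCoh}(X)$.

All spaces below are noetherian with bounded structure sheaf. On such a space, a quasi-coherent complex vanishes if its fibres at all geometric points vanish. For an ordinary noetherian ring this is [Ne, Lemma 2.12]. The general case follows because $\mathcal O$ is a finite extension of shifts of $H^0(\mathcal O)$-modules.

**Step 1: $\kappa_{E,E'}$ is an equivalence.** By the Künneth and projection formulas, $\kappa_{E,E'}$ is obtained from (3.2) by tensoring with $E\boxtimes E'$ and taking global sections. So it suffices to show that (3.2) is an equivalence.

Off the diagonal this is clear, since $\pi$ is an isomorphism there. Near the diagonal, take a standard chart $U$ étale over $X$. Let $W\subset U\times U$ be the open complement of $(U\times_XU)\setminus\Delta_U$. The natural map
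$$B_U\times_{U\times U}W\to B\times_{X\times X}W$$
is a map of étale $B$-spaces. It is bijective on geometric points, because a lift of $Z$ to $U$ is the same as a lift of each point of its support. So it is an isomorphism.

Hence the maps (3.2) for $X$ and for $U$ agree on $W$. The latter is an equivalence by Proposition 4.2(a) and base change. This proves Step 1, and the theorem for $F=\otimes^2$.

**Step 2: linearization.** Put $C_X(E)=\operatorname{cofib}\kappa_E^{\Lambda^2}$. This functor is polynomial of degree $\le2$ and preserves $0$ and filtered colimits. We have
$$\Lambda^2(E\oplus E')=\Lambda^2E\oplus(E\otimes E')\oplus\Lambda^2E',$$
so Step 1 shows that $C_X$ is additive. An additive polynomial functor is exact [BGMN, Prop. 2.15]. Thus $C_X$ preserves all colimits.

Let $\Phi(E)=\operatorname{colim}_n\Lambda^2(E[n])[-n]$ be the linearization of $\Lambda^2$. It is exact and commutes with pullback. Since $C_X$ is exact, it equals its own linearization:
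$$C_X(E)\simeq\operatorname{cofib}\kappa^\Phi_E.$$
Moreover, $D_g^\Phi=0$ for every étale $g$. Indeed, the geometric fibres of $g$ are finite sets, and $\Phi$ is additive.

**Step 3: for a standard chart $U$ with an étale map $j:U\to X$, we have $C_X(j_*E)\simeq C_U(E)$.** Put $G_X=D^\Phi_q(u^*j_*E)$ on $H$ and $G_U=D^\Phi_{q_U}(u_U^*E)$ on $H_U$. Recall the map $e:H'_U\to H$ from Lemma 3.1. By pasting of squares, the following two composites agree:
$$D_f^\Phi(j_*E)\xrightarrow{\kappa}R\Gamma(H,G_X)\xrightarrow{\alpha}R\Gamma(H'_U,G_U),$$
$$D_f^\Phi(j_*E)\xrightarrow{\beta}D^\Phi_{fj}(E)\xrightarrow{\kappa}R\Gamma(H_U,G_U)\xrightarrow{\rho}R\Gamma(H'_U,G_U).$$
It suffices to show that $\alpha,\beta,\rho$ are equivalences.

* The map $\beta$ is an equivalence because $D^\Phi_j=0$.
* The complex $G_U$ vanishes on the open set where $q_U$ is étale. That set and $H'_U$ cover $H_U$, so the restriction $\rho$ is an equivalence.
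* The map $\alpha$ comes from $G_X\to e_*(G_U|_{H'_U})$, which we test at a geometric point $Z$ of $H$. If $Z$ is reduced, both fibres vanish. Otherwise $Z\times_XU$ is a finite disjoint union of copies of $Z$, indexed by the fibre of $e$. The map on fibres is then an equivalence because $\Phi$ is additive.

**Step 4: generators.** By Nisnevich and Zariski Mayer–Vietoris [Lu, §3.4.2], every object of $\operatorname{QCoh}(X)$ is a finite extension of direct images from standard charts. So the objects $j_*\mathcal O_U$ generate $\operatorname{QCoh}(X)$ under colimits and shifts.

By Steps 2 and 3, it remains to show $C_U(\mathcal O_U)=0$. Since $\Lambda^2\mathcal O=0$, the map $\kappa^{\Lambda^2}_{\mathcal O}$ is
$$\Lambda^2R\Gamma(U,\mathcal O)\to R\Gamma(H_U,\ell).$$
It is an equivalence by Proposition 4.2(b) and base change. ∎

## 5. Proofs of Theorems A and B

Write $\psi=\psi^2$ and $\theta=\theta^2$. For a proper quasi-smooth morphism $g$, put $\varepsilon_g=\psi g_*-g_*\psi$.

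*Proof of Theorem B.* First suppose $d\ge0$. By (2.1) and additivity, $\varepsilon_g=K(D_g^{\otimes^2})-2K(D_g^{\Lambda^2})$. So Theorem 4.1 gives
$$\varepsilon_f=h_*\,\varepsilon_q\,u^*.\tag{5.1}$$

For $y\in K_n(B)$, base change and (D2) give $q^*q_*y=y+\ell\,\sigma^*y$. Hence
$$q^*\varepsilon_q(y)=\psi(y+\ell\,\sigma^*y)-(\psi y+\ell\,\sigma^*\psi y)=(\ell^2-\ell)\,\sigma^*\psi y.$$
Apply $q_*$. We have $q\sigma=q$, and $q_*q^*$ is multiplication by $1+\ell$, which is invertible once $2$ is inverted. Therefore
$$\varepsilon_q(y)=-q_*\Big((1-\ell)\,\frac{\ell}{1+\ell}\,\psi y\Big).\tag{5.2}$$

By Lemma 3.2(a), the class $1-\ell\in K_0(B)$ is the class of the structure sheaf of $\mathbb P(L_f)$. So (5.1), (5.2) and the projection formula give
$$\psi f_*x=f_*\big(\tau(L_f)\,\psi x\big),\qquad\text{where }\ \tau(L)=1-p_*\Big(\frac{\ell}{1+\ell}\Big).$$

It remains to identify $\tau(L)$, for $L$ as in Lemma 3.2(b). That lemma gives
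$$1+p_*\Big(\frac{t\ell}{1-t\ell}\Big)=S_t(L)\quad\text{in }K_0(X)[[t]].$$
Since $1-\ell$ is nilpotent, $1-t\ell=(1-t)+t(1-\ell)$ is already invertible in $K_0(\mathbb P(L))[t,(1-t)^{-1}]$. By Lemma 2.2(b) we may set $t=-1$, and we obtain
$$\tau(L)=\theta(L)^{-1}.\tag{5.3}$$
This proves the theorem for $d\geq0$.

If $d<0$, let $g:\mathbb P^{-d}_X\to X$ be the projection. The theorem holds for $g$ and for $fg$. Since $x=g_*g^*x$ and $\theta$ is multiplicative,
$$\psi f_*x=f_*\Big(\theta(L_f)^{-1}\,g_*\big(\theta(L_g)^{-1}\psi g^*x\big)\Big)=f_*\big(\theta(L_f)^{-1}\psi x\big).\qquad∎$$

*Proof of Theorem A.* Put
$$f_\sharp(x)=f_*\big(\operatorname{td}(T_f)^{-1}x\big).$$
Theorem B and (2.3) give
$$\psi f_\sharp=2^{-d}f_\sharp\,\psi.\tag{5.4}$$
So $f_\sharp$ maps $K_n(X)^{(i)}$ to $K_n(Y)^{(i-d)}$.

Now $f_*x=f_\sharp(\operatorname{td}(T_f)\,x)$, and $\operatorname{td}(T_f)\in1+F^1$. Hence $f_*F^i\subset F^{i-d}$, and $f_*^{\rm gr}=f_\sharp$ under the identification of Lemma 2.2(c). Under that identification, the equation $f_*x=f_\sharp(\operatorname{td}(T_f)\,x)$ is the Riemann–Roch formula. ∎

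## 6. The functorial theorem

Let $V(T)$ be the fundamental groupoid of $\mathcal K_{\mathbb Q}(T)$. It is the rationalized virtual category of perfect complexes. Let $\mathcal Pic_{\mathbb Q}(T)$ be the groupoid of $\mathbb Q$-line bundles on the ordinary space underlying $T$. In this section an *additive* functor is a symmetric monoidal functor between such groupoids, for example $\det:V(T)\to\mathcal Pic_{\mathbb Q}(T)$.

Let $\mathcal M_d$ be the presheaf of perfect complexes of Tor-amplitude $[-1,0]$ and rank $d$. We need a version of the rigidity principle of Riou and Eriksson [Ri], [Er].

**Lemma 6.1.** *Let $\mathcal F$ be $\mathcal K_{\mathbb Q}$ or $\mathcal Pic_{\mathbb Q}$. Let $\mathcal S$ be either a finite product of copies of $\mathcal K$ and $\mathcal K_{\mathbb Q}$, or $\mathcal M_d$. Two maps $\mathcal S\to\mathcal F$ that agree on $\pi_0$ over $\mathrm{Sm}$ are homotopic, and the homotopy is unique up to homotopy. In the first case, every natural map $\pi_0\mathcal S\to\pi_0\mathcal F$ on $\mathrm{Sm}$ is realized.*

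*Proof.* For $\mathcal S=\mathcal K^r$, the proof of Lemma 2.1 computes $\pi_i\operatorname{Map}(\mathcal S,\mathcal F)$ as a limit of the groups $\pi_i\mathcal F$ of products of Grassmannians. These vanish for $i=1,2$, since $K_1(\mathbb Z)$ and $K_2(\mathbb Z)$ are finite. The presheaf $\mathcal K_{\mathbb Q}$ is a sequential colimit of copies of $\mathcal K$, so the Milnor sequence gives the first case.

For the second, work on affine schemes. Let $\mathcal N_N$ parametrize $L\in\mathcal M_d$ with $N$ generating sections. Equivalently, it parametrizes a vector bundle of rank $N-d$ with a map to $\mathcal O^N$. So $\mathcal N_N$ is a vector bundle over $BGL_{N-d}$. Appending zero sections defines $\mathcal N=\operatorname{colim}\mathcal N_N$, which surjects onto $\mathcal M_d$.

The terms of the Čech nerve of this surjection are filtered colimits of open substacks of the $\mathcal N_N$. Smooth stacks with affine diagonal are left Kan extended from smooth algebras [EHKSY, App. A]. Hence so is $\mathcal M_d$, and we may restrict to smooth affine schemes.

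The fibres of $\mathcal N\to\mathcal M_d$ are $\mathbb A^1$-contractible. Indeed, given one generating family $s^0$, there are linear homotopies $(s,0)\sim(s,s^0)\sim(0,s^0)$ through generating families. So $\mathcal M_d$ is motivically equivalent to $BGL$, and the computation with Grassmannians applies again. ∎

Thus universal identities lift to canonical natural isomorphisms on $V$, and diagrams formed from these isomorphisms commute. In particular, additive operations are additive functors, and identities between them lift to isomorphisms of additive functors.

**Theorem 6.2.** *Let $f:X\to Y$ be proper and quasi-smooth of dimension $d$. For every $j$ there is a canonical isomorphism of additive functors $V(X)\to V(Y)$*
$$\operatorname{ch}_j(f_*x)\simeq f_\sharp\operatorname{ch}_{j+d}\big(\operatorname{td}(T_f)\,x\big),$$
*natural for cartesian squares.*

*Proof.* Each equality in the proof of Theorem B has one of three sources.

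* Theorem 4.1, Lemma 3.2(a), the additivity theorem, base change and the projection formula give natural homotopies.
* The inverse of $1+\ell$ is unique up to contractible choice.
* Universal identities lift canonically by Lemma 6.1. So does (5.3), which compares two maps $\mathcal M_d\to\mathcal K_{\mathbb Q}$.

We obtain a homotopy $\eta:\psi f_*\simeq f_*(\theta(L_f)^{-1}\psi(-))$ of maps $\mathcal K(X)\to\mathcal K_{\mathbb Q}(Y)$, natural for cartesian squares. We make it pointed by subtracting its value at $0$.

To make it additive we use Bass's fundamental theorem [TT, §6]. It gives maps of spectra
$$K(T)\xrightarrow{\ \iota\ }\Omega K(T\times\mathbb G_m)\xrightarrow{\ \partial\ }K(T)$$
with composite the identity, where $\iota$ is multiplication by the coordinate $z\in K_1(\mathbb G_m)$. They are natural in the category $\operatorname{Perf}(T)$, so they are $K(T)$-linear and commute with $f_*$.

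Apply $\eta$ to $f\times\mathbb G_m$. A looped homotopy respects addition, so $\partial\circ\Omega\eta\circ\iota$ is a monoidal isomorphism
$$\psi'f_*\simeq f_*\big(\theta(L_f)^{-1}\psi'(-)\big),\qquad\text{where }\psi'=\partial\circ\Omega\psi\circ\iota.$$
On $K_0$ we have $\psi'=2\psi$, since $\psi(z\cdot a)=2z\cdot\psi(a)$. Lemma 6.1 gives a monoidal isomorphism $\psi'\simeq2\psi$. Divide by $2$, rationalize the source, and use (2.3). This lifts (5.4) to an isomorphism of additive functors $V(X)\to V(Y)$.

Finally, consider the additive operations $\omega_m=\sum_{i\ne m}(2^i-2^m)^{-1}\operatorname{ch}_i$, with the convention $\operatorname{ch}_i=0$ for $i<0$. They commute with $\psi$, and
$$1-\operatorname{ch}_m=(\psi-2^m)\,\omega_m,\qquad(\psi-2^m)\operatorname{ch}_m=0.$$
Hence
$$\operatorname{ch}_jf_\sharp(1-\operatorname{ch}_{j+d})\simeq2^d\operatorname{ch}_j(\psi-2^j)f_\sharp\,\omega_{j+d}\simeq0,$$
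$$(1-\operatorname{ch}_j)f_\sharp\operatorname{ch}_{j+d}\simeq2^{-d}\omega_jf_\sharp(\psi-2^{j+d})\operatorname{ch}_{j+d}\simeq0.$$
Together these give $\operatorname{ch}_jf_\sharp\simeq f_\sharp\operatorname{ch}_{j+d}$. Apply this to $\operatorname{td}(T_f)\,x$. ∎

*Proof of Theorem C.* Take $j=1$ and use the universal identity $\det\operatorname{ch}_1=\det$. We obtain
$$\lambda_f(x)\simeq\det f_\sharp\operatorname{ch}_{d+1}\big(\operatorname{td}(T_f)\,x\big).\tag{6.1}$$
Suppose $y$ is a universal expression in perfect complexes with no components of weight $\le d$. Then (6.1) becomes
$$\lambda_f(y)\simeq\det f_\sharp\operatorname{ch}_{d+1}(y).\tag{6.2}$$

For the product $y$ in (1.1), we have $\operatorname{ch}_{d+1}(y)=\prod c_{k_i}(E_i)$. Hence, for any power series $Q$ in Chern classes with degree $d+1$ part $Q_{d+1}$,
$$\langle Q\rangle_{X/S}\simeq\det f_\sharp(Q_{d+1}).$$
Through this isomorphism, Lemma 6.1 lifts the Whitney formula and all other universal identities to compatible isomorphisms of intersection bundles. In particular, it makes $E\mapsto\langle\operatorname{ch}(E)\operatorname{td}(T_f)\rangle_{X/S}$ an additive functor.

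For $Q=\operatorname{ch}(E)\operatorname{td}(T_f)$, the isomorphism (6.1) is the one required. Since $f$ is flat, its ordinary base changes are derived base changes. All the stated compatibilities therefore follow from Theorem 6.2. ∎

**Remark 6.3.** For locally projective $f$, the bundles (1.1) agree rationally with Elkik's intersection bundles, which are those used in [EF]. When the $E_i$ are line bundles, this is Ducrot's description of the Deligne pairing ([Du]; see [EF, §8.1] for general bases).

Elkik's general bundles are obtained by universal formulas from Segre bundles. These are Deligne pairings of the tautological bundles $\xi$ on products of projective bundles $\varpi:\mathbb P(E)\to X$. If $E$ has rank $r$, then $\varpi_*\xi^i=S^i(E)$ and (2.2) give
$$\sum_m w^m\,\varpi_*(\xi-1)^m=(1+w)^{r-1}\gamma_{-w}(r-E).$$
So the lowest weight component of $\varpi_*(\xi-1)^{r-1+k}$ is the $k$-th Segre class of $E$. Ducrot's theorem and (6.2) then identify Elkik's Segre bundles with ours.
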